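\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title{Shokurov's rational connectedness conjecture with the optimal degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
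We prove that in a fibre of a log canonical Fano contraction, the centres of any finite set of divisors are joined by a tree of rational curves whose degree is at most the sum of their log discrepancies. For arbitrary singularities the same holds modulo the non-log canonical locus. It follows that the chains in the theorem of Hacon and M\textsuperscript{c}Kernan can be chosen of degree at most twice the dimension of the fibre, which is optimal.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}\label{s_intro}

Fano manifolds are rationally chain connected, and the proofs in \cite{Campana, KMM} bound the degree of the chains in terms of the dimension. Zhang \cite{Zhang} extended rational chain connectedness to kawamata log terminal Fano pairs. Hacon and M\textsuperscript{c}Kernan \cite{HM} extended it to the fibres of Fano contractions, which settled a conjecture of Shokurov \cite{Shokurov}. These later arguments go through the maximal rationally connected fibration and give no information about degrees. In this paper we find the optimal bound. Here is a special case:

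\textit{If $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is ample over $S$, then any two points of a connected fibre $F$ of $X\to S$ are joined by a chain $T\subset F$ of rational curves with $-(K_X+\Delta)\cdot T\leq 2\dim F$.}

The bound does not involve the singularities, the coefficients of $\Delta$, or the dimension of $X$. It comes from an inequality between degrees and log discrepancies.

\begin{definition}\label{d_tree}
A \textbf{rational tree} $T$ in $X$ is a morphism to $X$, possibly constant, from a connected nodal projective curve of arithmetic genus zero. We write $A\cdot T$ for the degree of the pullback of a $\QQ$-Cartier divisor $A$. We say that $T$ meets, or lies in, a subset if its image does.
\end{definition}

\begin{theorem}\label{t_main}
Let $(X,\Delta)$ be a log pair and let $f\colon X\to S$ be a projective morphism such that $A=-(K_X+\Delta)$ is $f$-ample. Let $F$ be a connected component of a fibre of $f$. Let $P_1,\dots,P_r$ be prime divisors over $X$ whose centres meet $F$, and let $a(P_i)$ be their log discrepancies.
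\begin{enumerate}
\item If $F$ meets $\Nlc(X,\Delta)$, then for each $i$ there is a rational tree $T$ in $F$ which meets both the centre of $P_i$ and $\Nlc(X,\Delta)$, such that
\[ A\cdot T\leq \max\{a(P_i),0\}. \]
\item If $F$ does not meet $\Nlc(X,\Delta)$, then there is a rational tree $T$ in $F$ which meets the centre of every $P_i$, such that
\[ A\cdot T\leq a(P_1)+\dots+a(P_r). \]
\end{enumerate}
\end{theorem}

When the log discrepancies vanish, $T$ is a point. So \eqref{t_main} is also a quantitative form of the connectedness principle of Koll\'ar and Shokurov. Applied to points, it gives Shokurov's conjecture with a bound:

\begin{corollary}\label{c_points}
Let $(X,\Delta)$, $f$, $A$ and $F$ be as in \eqref{t_main}. If $(X,\Delta)$ is log canonical along $F$, then any points $x_1,\dots,x_r\in F$ lie on a rational tree $T$ in $F$ with $A\cdot T\leq\sum\dim_{x_i}F$. Otherwise every $x\in F$ is joined to $\Nlc(X,\Delta)$ by a rational tree $T$ in $F$ with $A\cdot T\leq\dim_xF$.
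\end{corollary}

The next statement contains the main theorem of \cite{HM}.

\begin{corollary}\label{c_hm}
Let $(X,\Delta)$ be a log pair and let $f\colon X\to S$ be a projective morphism such that $A=-(K_X+\Delta)$ is $f$-nef and $-K_X$ is $f$-big. Let $F$ be a connected component of a fibre of $f$, and let $g\colon Y\to X$ be a proper birational morphism.
\begin{enumerate}
\item If $F$ meets $\Nklt(X,\Delta)$, then every point of $g^{-1}(F)$ is joined to $g^{-1}\Nklt(X,\Delta)$ by a chain of rational curves in $g^{-1}(F)$ of $g^*A$-degree at most $\dim F$.
\item Otherwise any two points of $g^{-1}(F)$ are joined by a chain of rational curves in $g^{-1}(F)$ of $g^*A$-degree at most $2\dim F$.
\end{enumerate}
Both bounds are attained for every value of $\dim F$.
\end{corollary}

The theorem of Hacon and M\textsuperscript{c}Kernan has been extended in several ways. Broustet and Pacienza \cite{BP} treat big anticanonical divisors. Fujino proves rational chain connectedness modulo the non-log canonical locus \cite[Theorem 1.14]{Fujino21}, which is \eqref{c_points} without the bounds, and he treats complex analytic spaces in \cite{Fujino26}. Chen and Tseng \cite{CT} and Xu \cite{Xu} show that the smooth locus of a kawamata log terminal Fano variety is rationally connected. These results are qualitative. On singular varieties, degree bounds are known for a single curve, such as one spanning an extremal ray \cite{Kawamata, JLR1}. We know of no bound in the literature for a connecting chain which is uniform in the singularities, or which applies to the special fibres of a singular contraction.

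We now outline the proof of \eqref{t_main}. Our trees are reductions of non-archimedean discs $\phi$ in a log resolution of $X$. On such a disc the log discrepancy is a piecewise linear function $h$. Suppose that $\phi$ crosses each $P_i$ once and meets no other exceptional divisor. A local form of bend and break, \eqref{p_bb}, simplifies $\phi$ until
\[ A\cdot T\leq \sum a(P_i)+(\text{the slope of $h$ at the boundary}). \]
So we need discs which run outwards to a place where $h$ is small. It is easy to find a curve of higher genus which does this. In characteristic $p$, the Frobenius morphism makes the part which carries the genus very short, and a maximum principle, \eqref{l_shrink}, then cuts that part off. The resulting discs lift to characteristic zero. This proves (1). For (2) we move each centre into a minimal log canonical centre $W$, and show that the log discrepancy drops by at least the degree spent. We then join the new centres inside $W$.

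The use of Frobenius goes back to Mori \cite{Mori}. Du, Guo and Xie \cite{DGX} produce rational curves on Fano manifolds by decreasing the area of holomorphic discs, in analogy with Myers's theorem, and \eqref{p_bb} plays a similar role here. For another way to control the degree which breaks off, see \cite{JLR3}. The finite dimensional models in \eqref{l_finite} follow Elkik \cite{Elkik} and Drinfeld \cite{Drinfeld}. Inside $W$ we use the free curves of Jovinelly, Lehmann and Riedl \cite{JLR2} and the adjunction formula of Fujino and Hashizume \cite{FH}.

\section{Notation and conventions}\label{s_notation}

The ground field $k$ is $\mathbb C$, except in \S\ref{s_bb} and \S\ref{s_discs}, where it is any algebraically closed field. A \emph{log pair} $(X,\Delta)$ consists of a normal variety and an effective $\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier. The loci $\Nklt(X,\Delta)$ and $\Nlc(X,\Delta)$ are the unions of the centres of the divisors with $a(P)\leq0$ and $a(P)<0$ respectively. Fibres are taken over closed points.

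The degrees of a fixed $\QQ$-Cartier divisor on rational trees form a discrete set. Pointed stable maps of genus zero and bounded degree to the fibres of $X\to S$ form a proper family over $S$. So the existence of a rational tree of bounded degree meeting given closed subsets is a closed condition, and it may be checked after extending the ground field.

A \emph{valued field} is a complete discretely valued field $K\supset k$ with algebraically closed residue field $\kappa$, whose valuation $\val\colon K^*\to\QQ$ is trivial on $k$. Its valuation ring is $R$, and $t$ is a uniformiser. We enlarge $K$ whenever this is convenient.

Let $\mathcal C$ be a flat curve over $R$ with smooth generic fibre and reduced special fibre, and let $o$ be a closed point of the special fibre. The set $\Omega$ of Berkovich points which specialise to $o$ is called a \emph{domain}. We use the following standard facts \cite{Bosch, BL, BPR}.
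\begin{itemize}
\item The normal ring $O=\hat\OO_{\mathcal C,o}$ is the ring of analytic functions on $\Omega$ bounded by one. We write $\Sigma=\Spec O\setminus\{o\}$. For the disc $\DD=\{|u|<1\}$ we have $O=R[[u]]$.
\item The ends $e$ of $\Omega$ correspond to the branches of $O/t$. We write $\zeta_e\in\Sigma$ for the generic point of a branch and $\kappa[[u_e]]$ for its normalisation. The colength $\delta(\Omega)$ of $O/t$ in $\prod\kappa[[u_e]]$ is the genus of $\Omega$ (loops included), plus the number of ends, minus one.
\item $\Omega$ retracts onto a \emph{skeleton}. This is a finite metric graph with rational edge lengths and one open edge for each end. We may add to it the ray to a $K$-point. The inverse image of a connected open subset with rational endpoints is again a domain.
\end{itemize}
If a function $h$ is affine near each end, then $h(e)$ is its limit at $e$, and $\partial h$ is the sum of its outward slopes at the ends.

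\section{Some examples}\label{s_examples}

Let $H_0,\dots,H_n$ be the coordinate hyperplanes in $\PP^n$ and let $\Delta=\sum(1-\alpha_i)H_i$, where $\alpha_i\leq1$ and $\sum\alpha_i>0$. Then every curve has $A$-degree at least $\sum\alpha_i$. Split the indices into two non-empty sets $I_1$ and $I_2$. The linear spaces $\bigcap_{i\in I_1}H_i$ and $\bigcap_{i\in I_2}H_i$ are disjoint, and blowing them up gives divisors of log discrepancies $\sum_{I_1}\alpha_i$ and $\sum_{I_2}\alpha_i$. So for $r=2$, equality occurs in (2) of \eqref{t_main} for every pair of non-negative rational log discrepancies.

Now take $\alpha_0=-\epsilon$ and $\alpha_1=\dots=\alpha_n=1$. The least degree of a tree from a general point to $H_0$ is $n-\epsilon$. So (1) of \eqref{t_main} cannot be improved, and $\epsilon=0$ gives equality in (1) of \eqref{c_hm}. A connected curve through two general points of $(\PP^1)^n$ dominates each factor, so it has degree at least $2n$. This gives equality in (2) of \eqref{c_hm}.

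One cannot bound the number of curves in place of their degree. The minimal resolution of an $A_m$ singularity is a Fano contraction for a suitable small boundary, and its special fibre is a chain of $m$ curves. Finally, in (2) of \eqref{t_main} ample cannot be weakened to nef and big, because of the elliptic ruled surface in \cite[\S3]{HM}.

\section{Bend and break on a domain}\label{s_bb}

In this section and the next, $S$ is an affine variety, $Y$ is a smooth variety of dimension $n$ projective over $S$, and $E=\sum_{j\geq1}E_j$ is a reduced simple normal crossings divisor. Nef and ample are meant over $S$. Let $s_j$ be the section defining $E_j$, and put $E_0=0$ and $s_0=1$. Fix a very ample divisor $L$ such that each $L-E_j$ is generated by finitely many sections $g_{jl}$, where the $g_{0l}$ embed $Y$ over $S$.

A \emph{map} on a domain $\Omega$ is a $k$-morphism $\phi\colon\Sigma\to Y$ whose image is not contained in $E$. A map on $\DD$ is called a \emph{disc}. Each end gives an arc $\phi_e\colon\Spec\kappa[[u_e]]\to Y$. On a semistable model on which $\phi$ is a morphism, the curves over $o$ define an effective cycle $T_\phi$ in a fibre of $Y_\kappa\to S_\kappa$. We put $D\cdot\phi=D\cdot T_\phi$. If $\phi$ is a disc then $T_\phi$ is a rational tree. It contains the origin of $\phi_e$ and the reduction of $\phi(p)$ for every $K$-point $p$.

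Let $\sigma\neq0$ be a rational section of $\phi^*\OO_Y(D)$, and let $\deg\sigma$ be the degree of its divisor on $\Omega$. The slope formula reads
\[ D\cdot\phi=\deg\sigma+\partial\val\sigma. \]
If $\sigma$ has no zero or pole at $\zeta_e$, then the slope at $e$ is $-\ord_e\sigma$, the order being taken in $\phi_e^*\OO_Y(D)$. In particular, put $\lambda_j=\val\phi^*s_j\geq0$ and let $N_j$ be the number of zeros of $\phi^*s_j$ in $\Omega$. Then $E_j\cdot\phi=N_j+\partial\lambda_j$. The \emph{complexity}
\[ c(\phi)=\sum_{j\geq0}\bigl((L-E_j)\cdot\phi+N_j\bigr) \]
is a non-negative integer, and it does not increase when $\Omega$ is shrunk.

\begin{definition}\label{d_good}
Fix a set $J$ of indices $j\geq1$. We mark $\Omega$ with $K$-points in one of two ways.
\begin{enumerate}
\item[(I)] We are given $p_1\in\Omega$, a $K$-point $z$ of $Y\setminus E$ and a non-zero $\ell\in z^*\OO_Y(-L)$. We require that $\phi(p_1)=z$, and that $\ell$ extends to a section of $\phi^*\OO_Y(-L)$ on $\Sigma$. Put $m_j=0$ for all $j$.
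\item[(II)] We are given $p_1,\dots,p_r\in\Omega$. We require that $\phi(p_i)\in E_i$, and that $\phi^*E$ has multiplicity one at $p_i$. Put $m_j=1$ for $1\leq j\leq r$ and $m_j=0$ otherwise.
\end{enumerate}
A map $\phi$ which meets these requirements is \textbf{good} if $N_j=m_j$ for every $j\in J$.
\end{definition}

Given a $\QQ$-divisor $B=\sum_{j\geq1}(1-a_j)E_j$, we write
\[ A=-(K_Y+B),\qquad h=\sum a_j\lambda_j,\qquad d_B(\phi)=A\cdot\phi+\sum(1-a_j)(N_j-m_j). \]
We put $\cost(B)=n+1$ in case (I) and $\cost(B)=a_1+\dots+a_r$ in case (II). If $\phi$ is good and $a_j\leq1$ for all $j\notin J$, then $A\cdot\phi\leq d_B(\phi)$.

\begin{proposition}\label{p_bb}
Let $\phi$ be a good map on $\Omega$ such that
\[ d_B(\phi)>\cost(B)+(n+1)\delta(\Omega)+\partial h. \]
Then, after enlarging $K$, there is a good map $\phi'$ on $\Omega$ with the same values $\lambda_j(e)$, such that $L\cdot\phi'\leq L\cdot\phi$ and $c(\phi')<c(\phi)$.
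\end{proposition}

\begin{proof}
Put $m=n+1$ in case (I) and $m=r$ in case (II). By the slope formula the hypothesis says that
\[ \sum N_j-(K_Y+E)\cdot\phi>m+(n+1)\delta(\Omega).\tag{a} \]

\emph{Step 1: an affine model.} Let $\mathcal L=\phi^*\OO_Y(L)$, and let $M_j$ be the part of $\phi^*E_j$ supported on $t=0$. Let $\WW^\circ\to\Sigma$ parametrise a point $y\in Y$, an isomorphism $\xi\colon\OO_Y(L)|_y\to\mathcal L$, and elements $\eta_j\in\OO_Y(E_j)|_y\otimes\OO_\Sigma(-M_j)$ which map to $s_j(y)$. Locally this divides the coordinate defining $E_j$ by an equation of $M_j$. So $\WW^\circ$ is smooth of relative dimension $n+1$, and $\phi$ is a section of it.

The sections $w_{jl}=\xi(g_{jl}\eta_j)$ of $\mathcal L(-M_j)$, together with generators of $k[S]$, embed $\WW^\circ$ in a vector bundle over $\Sigma$. As $\Sigma$ is quasi-affine, $\mathcal L^{-1}(M_j)$ is generated by finitely many sections. We may assume that one of them, $\ell_j$, vanishes at no $\zeta_e$. Multiplying by these sections embeds $\WW^\circ$ in an affine space over $O$. Let $\WW$ be its closure. If $d_{je}=\min_l\ord_e(\ell_jw_{jl}(\phi))$, then the slope formula for $\ell_j\eta_j$ gives
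\[ \sum_ed_{je}=\deg\ell_j+(L-E_j)\cdot\phi+N_j.\tag{b} \]

\emph{Step 2: an index computation.} A general linear projection $x\colon\WW\to\Af^{n+1}_O$ is \'etale at the points $\phi(\zeta_e)$. Let $\Theta$ be the relative tangent module of $\WW$ along $\phi$ over $O[1/t]$. Then $dx\colon\Theta\to O[1/t]^{n+1}$ is injective, and its cokernel has finite dimension $q$ over $K$.

Let $\mathcal A$ be the logarithmic Atiyah bundle of $L$, an extension of $T_Y(-\log E)$ by $\OO_Y$. The natural map $\phi^*\mathcal A\to\phi^*T_{\WW^\circ/\Sigma}$ has determinant $\prod\eta_j$. Composing with $dx$ and taking the determinant, we get a section $\sigma$ of $\phi^*\OO_Y(K_Y+E)$ which vanishes at no $\zeta_e$, with $\deg\sigma=q+\sum N_j$. By (a),
\[ \sum_e\ord_e\sigma=q+\sum N_j-(K_Y+E)\cdot\phi>q+m+(n+1)\delta(\Omega). \]
Now $\ord_e\sigma$ is the index of the lattice $\Lambda_e=dx(\phi_e^*\mathcal A)\subset\kappa((u_e))^{n+1}$ relative to $\kappa[[u_e]]^{n+1}$. So there are $N=q+m+1$ elements $v_1,\dots,v_N\in O^{n+1}$ whose images in $\bigoplus_e\kappa((u_e))^{n+1}/\Lambda_e$ are linearly independent over $\kappa$.

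\emph{Step 3: a family of maps.} Choose $u$ so that $O$ is finite and free over $R[[u]]$. Let $P=R[[\alpha_1,\dots,\alpha_N]]$, and let $\mathcal E$ be the $(t,\alpha)$-adic completion of $O[[\alpha]][1/u]$. Since $\mathcal E/(t,\alpha)=\prod\kappa((u_e))$, there is a unique $\psi\in\WW(\mathcal E)$ congruent to $\phi$ with
\[ x(\psi)=x(\phi)+\sum\alpha_iv_i. \]
Expand the coordinates of $\psi$ in a basis of $O$ over $R[[u]]$. Let $I\subset P$ be generated by the coefficients of the negative powers of $u$. Then $I\subset\mathfrak p=(\alpha)$, and $\psi$ gives a point of $\WW(O[[\alpha]]/I)$.

We claim that $\dim(P/I)_{\mathfrak p}\geq N-q$. Identify the formal neighbourhood of $\phi$ over $O[1/t]$ with that of the zero section of $\Theta$. Let $V$ be a $K$-linear complement to $dx(\Theta)$. Degree by degree we can solve
\[ x(\vartheta)+\nu=x(\phi)+\sum\alpha_iv_i \]
for $\vartheta\in\Theta[[\alpha]]$ and $\nu\in V[[\alpha]]$ without constant terms. Modulo the $q$ components of $\nu$ and any power of $\mathfrak p$, the point $\vartheta$ agrees with $\psi$, because $x$ is \'etale. Its coordinates involve no negative powers of $u$. So $IK[[\alpha]]\subset(\nu)$. As $K[[\alpha]]$ is the completion of $P_{\mathfrak p}$, the claim follows.

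Impose $\psi(p_1)=\phi(p_1)$ in $\WW^\circ$ in case (I), and $\psi(p_i)\in E_i$ in case (II). Near $\mathfrak p$ these are $m$ equations. Since $N-q-m=1$, they hold on some two dimensional integral quotient $Q$ of $P/I$ whose spectrum contains $\mathfrak p$. Localise the normalisation of $Q$ at a minimal prime over $t$. Let $R'$ be a complete discrete valuation ring with algebraically closed residue field which dominates this localisation. Normalising the curve defined by the same prime gives a local homomorphism $Q\to\kappa[[\theta]]$, which kills $t$ but not all of the $\alpha_i$. Applying $Q\to R'$ to the coefficients of $\psi$ gives a point $\phi'$ of $\WW$ with values in $O\otimes_{R[[u]]}R'[[u]]$. This is the ring of $\Omega$ over the larger field.

If a closed subscheme of $\WW$ misses the points $\phi(\zeta_e)$, then its inverse image under $\psi$ is finite over $Q$. So its length over the generic point is at most its length over $\mathfrak p$. Apply this to $\WW\setminus\WW^\circ$ and to the closures of the divisors $\eta_j=0$. We find that $\phi'$ is a section of $\WW^\circ$, that it has the same values $\lambda_j(e)$, and that $N_j(\phi')\leq N_j(\phi)$. Multiplicity one at $p_i$ is an open condition, and in case (I) the isomorphism $\xi$ transports the extension of $\ell$. Thus $\phi'$ is good.

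\emph{Step 4: the complexity drops.} On the branch $e$, the functions $\ell_jw_{jl}(\psi)$ become elements of $\kappa[[\theta,u_e]]$. Their least order in $u_e$ is $d_{je}(\phi')$, and after setting $\theta=0$ it is $d_{je}(\phi)$. So $d_{je}(\phi')\leq d_{je}(\phi)$. By (b), we are done unless equality holds for all $j$ and $e$.

Suppose that it does. Then each vector $(\ell_jw_{jl}(\psi))_l$ is a power of $u_e$ times a unimodular vector. For $j=0$ this says that $\psi$ defines a morphism $\Spec\kappa[[\theta,u_e]]\to Y$. In local trivialisations it then says that $\xi(\psi)/\xi(\phi)$ and all the $\eta_j(\psi)/\eta_j(\phi)$ are units of $\kappa[[\theta,u_e]]$. Write $\alpha_i=\bar\alpha_i\theta^b+\cdots$, where $b\geq1$ and not all $\bar\alpha_i$ vanish. As $x$ is \'etale, $\psi\equiv\phi$ modulo $\theta^b$, and the term of order $b$ is a tangent vector at $\phi(\zeta_e)$. On this vector the forms $d\xi/\xi$ and $d\eta_j/\eta_j$, and the differentials of local coordinates on $Y$, take values in $\kappa[[u_e]]$. So it lies in $\phi_e^*\mathcal A$. Hence $\sum\bar\alpha_iv_i\in\Lambda_e$ for every $e$, contrary to the choice of the $v_i$.
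\end{proof}

We use \eqref{p_bb} to shrink a domain to a disc. The following hypotheses will be referred to as $(*)$:
\begin{itemize}
\item $a_j\leq1$ for $j\notin J$, and $\cost(B)\geq0$.
\item $L'$ is a nef Cartier divisor such that $A+L'$ is nef, and $L'=0$ in case (I).
\item The marked points lie in a disc $\DD=\{|u|<1\}$, and $u(p_1)=0$.
\item $\beta$ and $\epsilon$ are rational numbers. Either there is one marked point and $\epsilon=0$, or else all $a_j\geq0$, $0<\epsilon\leq1$ and $\beta<\epsilon\val u(p_i)$ for all $i$.
\end{itemize}

Suppose that $\DD$ is a component of the complement of a skeleton $\GG$ of $\Omega$, attached at a vertex $\omega$. Let $\bar h$ be the harmonic function on $\GG$ which agrees with $h$ at the ends. Let $G$ be Green's function. It vanishes at the ends, it is harmonic away from $\omega$, and its outgoing slopes at $\omega$ have sum $-1$.

\begin{lemma}\label{l_shrink}
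Assume $(*)$, and let $\phi$ be a good map on $\Omega$ with $L'\cdot\phi\leq d'$. There is a constant $C$, depending only on $n$, $\cost(B)$, $d'$, the genus of $\Omega$ and the number of edges of $\GG$, with the following property. If $\bar h(\omega)+CG(\omega)\leq\beta$, then there is a good disc $\phi'$ with
\[ h(e)\leq\beta,\qquad d_B(\phi')\leq\cost(B)+\epsilon,\qquad L'\cdot\phi'\leq d'. \]
\end{lemma}

\begin{proof}
Replace $L$ by $L+ML'$, where $M>L\cdot\phi$. Then $L\cdot\phi'\leq L\cdot\phi$ implies $L'\cdot\phi'\leq d'$. Let $\GG^+$ be the union of $\GG$ and the ray from $\omega$ to $p_1$. Consider the connected open subsets $\GG'\subset\GG^+$ with rational endpoints whose inverse image $\Omega'$ contains the marked points. There is an upper bound $\delta_0$ for $\delta(\Omega')$ in terms of the genus and the number of edges. Choose an integer $C>\cost(B)+(n+1)\delta_0+d'$.

Define $b$ on $\GG$ as $\bar h+CG$ plus the non-negative constant which makes $b(\omega)=\beta$. On the ray put $b=\beta-\epsilon\val u$. Call $(\Omega',\phi')$ admissible if $\phi'$ is a good map on $\Omega'$, $L\cdot\phi'\leq L\cdot\phi$, and the function $h$ of $\phi'$ satisfies $h\leq b$ at every end. Then $(\Omega,\phi)$ is admissible. Among admissible pairs, over all valued fields extending $K$, choose one of least complexity.

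Under the second alternative in $(*)$ we have $h\geq0>b$ on the part of the ray spanned by the retractions of the marked points. Under the first, if $h\leq b$ near $p_1$ then a very small disc about $p_1$ has $d_B=0$, and we are done. So we may assume that $h>b$ near $p_1$. Replace $\GG'$ by the component of $\{h>b\}\cup\{p_1\}$ which contains $p_1$. The pair is still admissible and of least complexity. Now $h=b$ at each end, so $\partial h\leq\partial b$. By \eqref{p_bb} and minimality,
\[ -d'\leq d_B(\phi')\leq\cost(B)+(n+1)\delta(\Omega')+\partial b. \]
If $\omega\in\GG'$ then $\partial b=-C$, which is impossible. So $\Omega'$ is a disc in $\DD$, with $\delta(\Omega')=0$, $\partial b=\epsilon$ and $h(e)\leq\beta$.
\end{proof}

\section{Construction of discs}\label{s_discs}

From now on $k$ has characteristic zero. An arc or a disc over $k((t))$ is \emph{algebraic} if its coordinates are algebraic over $k(t)$ or $k(t,u)$ respectively. A \emph{disc through $z$} is a disc $\phi$ with $\phi(0)=z$ and $N_j=0$ for all $j\in J$. By a \emph{reduction} we mean the reduction modulo a maximal ideal of a finitely generated subring of $k$ over which the data are defined.

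\begin{lemma}\label{l_finite}
Fix an integer $d$.
\begin{enumerate}
\item In case (II) with $r=1$, there are finitely many algebraic good discs such that the vector $(\lambda_j(e))_j$ of any good disc of complexity at most $d$ is a non-negative linear combination of their vectors.
\item Let $z\in Y(k[[t]])$ be an algebraic arc not contained in $E$, and let $\beta\in\QQ$. Suppose that for a Zariski dense set of reductions there is a disc through $z$ of complexity at most $d$ with $h(e)<\beta$. Then there is a disc through $z$ with $h(e)<\beta$ over a finite extension of $k((t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put the marked point at $u=0$. Let $\WW^\circ$ now be the variety of all $(y,\xi,\tau,\eta)$, where $\xi$ trivialises $\OO_Y(L)|_y$, the $\tau_j$ are scalars, $\eta_j\in\OO_Y(E_j)|_y$ and $s_j(y)=\tau_j\eta_j$, with $\tau_0=\eta_0=1$. It is smooth over the affine space of the $\tau_j$. Embed it by $\tau$ and by the vector $w$ formed by generators of $k[S]$ and the $w_{jl}=\xi(g_{jl}\eta_j)$. Let $\WW$ be the closure and $I$ its ideal. Put $\mathfrak a_j=(w_{jl})_l$ and $\mathfrak a=\prod_{j\geq0}\mathfrak a_j$. Then $\WW^\circ=\WW\setminus V(\mathfrak a_0)$.

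As $R[[u]]$ is factorial, discs are given by points $(\tau,w)\in\WW(R[[u]])$ such that $\tau_j\in R\setminus0$, $\mathfrak a(w)\not\subset(t)$, and $\mathfrak a_0(w)$ has no zero on $\DD$. We have $\lambda_j(e)=\val\tau_j$, the ideal $\mathfrak a_j(w)$ defines $\phi^*E_j$ on $\DD$, and $\mathfrak a(w)$ reduces to $(u^{c(\phi)})$ modulo $t$.

By smoothness, $\WW\setminus V(\mathfrak a)$ is covered by the non-vanishing loci of finitely many polynomials $H\in\mathfrak a$ of the following kind. There is a tuple $\Phi$ of elements of $I$ such that $HI\subset(\Phi)$, and $H$ is divisible by a maximal minor of $\partial\Phi/\partial w$. Some power $\mathfrak a^\nu$ lies in the ideal generated by $I$ and these $H$. So if $c(\phi)\leq d$, then some $H(w)$ is a unit times a distinguished polynomial $Q$ of degree at most $\nu d$. Let $w^\flat$ be the remainder of $w$ on division by $u^2Q^2$. Then:
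\begin{itemize}
\item[(i)] $H(w^\flat)=QU$, where $U\in R[u]$ and $U(0)\in R^*$, and $u^2Q^2$ divides $\Phi(w^\flat)$.
\item[(ii)] The $\tau_j$ are non-zero, $(\mathfrak a_j(w^\flat),Q)=(u^{m_j})$ in $K[u]$ for $j\in J\cup\{0\}$, and $w^\flat$ modulo $u^2$ satisfies the condition at the marked point.
\end{itemize}

Conversely, suppose that $(\tau,Q,w^\flat)$ is defined over $R$, with $Q$ monic, and satisfies (i) and (ii). Apply Newton's method in $R[[u]]$ to the variables of the minor. It gives $w\equiv w^\flat$ modulo $u^2Q$ with $\Phi(w)=0$. Then $H(w)$ is $Q$ times a unit, so $(\tau,w)\in\WW$ and $\mathfrak a_j(w)=(\mathfrak a_j(w^\flat),Q)$. So we get a disc of the required kind with $\lambda_j(e)=\val\tau_j$. It is algebraic if the data are.

The data have bounded degree. So (i) defines an affine scheme of finite type over $k$, and (ii) says that the generic point lies in a certain constructible subset. Write this subset as a finite union of smooth irreducible locally closed sets $Z$, and take resolutions $\tilde Z\supset Z$ of their closures. The data of a disc give an $R$-point of some $\tilde Z$. So $(\val\tau_j)_j$ is a non-negative combination of the finitely many non-zero vectors $(\ord_P\tau_j)_j$, where $P$ is a prime divisor on $\tilde Z$. Each of these is realised by a general algebraic arc transverse to $P$. This proves (1).

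In (2), the existence of data with $\sum a_j\val\tau_j<\beta$ is a first order statement about a valued field. Its parameters lie in $k_0[[t]]$, for a finitely generated ring $k_0\subset k$. Algebraically closed valued fields admit elimination of quantifiers \cite{Robinson}. So in such fields the statement depends only on the orders of finitely many elements of $k_0[[t]]$. A general reduction preserves these orders. Hence the statement holds over the algebraic closure of $k((t))$.
\end{proof}

\begin{proposition}\label{p_point}
Let $\mu\colon Y\to X$ be a birational morphism to a normal variety projective over $S$, with $H^0(X,\OO_X)=k[S]$. Suppose that $E$ contains the exceptional locus, and let $J$ index the exceptional divisors. Suppose that $a_j\leq1$ for $j\notin J$, that $A$ is nef, and that $A-D$ is ample for an effective $\QQ$-divisor $D$ supported on $E$. Let $z\in Y(k[[t]])$ be an algebraic arc, not contained in $E$, whose origin lies over $s\in S$.

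Then for every rational $\beta>0$ there is a disc through $z$ with $h(e)<\beta$, defined over a finite extension of $k((t))$. If some $E_j$ with $a_j<0$ meets the fibre $Y_s$, then this also holds for $\beta=0$.
\end{proposition}

\begin{proof}
If $\beta=0$, choose a second algebraic arc $z'\neq z$, not contained in $E$, with origin in $E_j\cap Y_s$ and with $h(z')<0$. It suffices to take its contact with $E_j$ large and its other contacts at most one. If $\beta>0$, ignore $z'$ below.

We first find a map on some domain. Let $\hat X=\Spec\bigoplus_{m\geq0}H^0(X,mH)$, where $H$ is very ample, and let $o$ be the point of the vertex over $s$. Then $\hat X$ is normal of dimension $n+1$. Outside a closed subset $Z$ of codimension at least two, it is smooth and maps to the complement of the exceptional locus in $Y$. Lift $z$ and $z'$ to algebraic arcs in $\hat X$ with origin $o$. Their graphs lie on curves in $\hat X\times\Af^1_t$. Intersect $n$ general hypersurfaces of large degree containing these curves. By Bertini's theorem we get a surface which has isolated singularities and meets $Z\times\Af^1$ in a finite set. Its fibre $t=0$ is generically reduced, and the generic points of this fibre map to $Y\setminus E$.

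By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, the punctured completion of this surface at $(o,0)$ is connected. As it is regular, it is irreducible. So the normalisation has a single point over $(o,0)$. This point defines a domain $\Omega$ and a map $\phi$, with $N_j=0$ for $j\in J$ and $h=0$ at every end. There are points $p_1,p'\in\Omega$ which map to $z$ and $z'$. Choose an algebraic section of $\phi^*\OO_Y(-L)$ on $\Sigma$ whose value $\ell$ at $p_1$ is non-zero. Then $\phi$ is good for the resulting marking of type (I).

Remove from $\Omega$ a small closed disc about $p'$. This creates an end with $h=h(z')<0$. Choose a skeleton $\GG$ such that $p_1$ retracts to a vertex $\omega$. In both cases the maximum principle gives $\bar h(\omega)<\beta'<\beta$ for some rational $\beta'$.

For any good disc, pairing the extension of $\ell$ with $g_{jl}s_j$ gives an element of $R[[u]]$ divisible by a constant of valuation $\lambda_j(e)$. Evaluating at $p_1$ we get
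\[ \lambda_j(e)\leq\min_l\val\langle\ell,g_{jl}s_j(z)\rangle.\tag{c} \]
We may assume that $D$ has support $E$. Put $B'=B+\eta D$, with associated function $h'\leq h$. By (c) we may fix $0<\eta<1$ so small that $h(e)-h'(e)<\beta-\beta'$ for every good disc.

All of these data are algebraic. So a general reduction to characteristic $p$ preserves the genus, the skeleton, the values $\lambda_j(e)$, the goodness of $\phi$ and the bound (c). For a power $q$ of $p$, replace $O$ and $R$ by $O^{1/q}$ and $R^{1/q}$, and compose $\phi$ with $\Spec O^{1/q}\to\Spec O$. This preserves the marking, the genus and the values $\lambda_j(e)$, and it divides all lengths in $\GG$ by $q$. So $G(\omega)$ tends to zero as $q$ grows, while $\bar h'(\omega)<\beta'$ is unchanged. For large $q$, \eqref{l_shrink} gives a good disc $\phi'$ with $h'(e)\leq\beta'$ and $d_{B'}(\phi')\leq n+1$. In particular $h(e)<\beta$.

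Finally $A-\eta D$ is ample, and $E_j$ has positive coefficient in $B'$ for every $j\notin J$. So the bound on $d_{B'}(\phi')$ bounds $c(\phi')$ independently of the reduction, and (2) of \eqref{l_finite} applies.
\end{proof}

The Frobenius morphism destroys transversality, so markings of type (II) need a further argument. Let $\gamma$ be an algebraic good map of type (II) on a disc $\{|u|<\rho\}$, where $\rho>1$, with marked points in $\DD$. Let $u_0$ be a variable and let $k_1$ be the algebraic closure of $k(u_0)$. We call $z=\gamma(u_0)\in Y(k_1[[t]])$ the \emph{generic value} of $\gamma$. It is an algebraic arc over $k_1$.

\begin{proposition}\label{p_glue}
Assume $(*)$ for the marked points of $\gamma$. Let $\Gamma$ be a disc through $z$, over a finite extension of $k_1((t))$, with $h(e)<\beta$ and $L'\cdot\Gamma=0$. Then there is a good disc $\phi'$ with
\[ h(e)<\beta,\qquad d_B(\phi')\leq\cost(B)+\epsilon,\qquad L'\cdot\phi'\leq L'\cdot\gamma. \]
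\end{proposition}

\begin{proof}
Write the extension as $k_1((t^{1/m}))$, and let $w$ be the coordinate of $\Gamma$. Lift $\gamma$ and $\Gamma$ to the $\mathbb G_m$-bundle $Y^\times$ of $L$ in such a way that $\Gamma(0)=\gamma(u_0)$. The variety $Y^\times$ is smooth and quasi-affine. Since the characteristic is zero, $u_0\mapsto u_0+v$ extends to a $k$-homomorphism $k_1\to k_1[[v]]$ which is the identity modulo $v$. Apply it to the coefficients of $\Gamma$. We get a map $\Gamma(v,w)$ on the open unit bidisc with
\[ \Gamma(v,0)=\gamma(u_0+v). \]
It avoids $E_j$ for $j\in J$. For $|w|$ close to one, $h$ depends only on $|w|$ and is the same as for $\Gamma$. So we may fix a constant $w_0$ with $|w_0|<1$, and $\beta'<\beta$, such that $h$ is constant and less than $\beta'$ on $|w|=|w_0|$.

Fix a radius $1<\rho'<\rho$, and a constant $\pi$ with $\val\pi>0$ small. Cover the annulus $|\pi|^2\leq|u-u_0|\leq\rho'$ by
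\[ U_1=\{|\pi|\leq|u-u_0|\leq\rho'\},\qquad U_2=\{|\pi|^2\leq|u-u_0|\leq|\pi|\}. \]
For large $N$ we glue $\gamma$ on $U_1$ to $\Gamma(u-u_0,w_N(u))$ on $U_2$, where
\[ w_N(u)=w_0\bigl(\pi^2/(u-u_0)\bigr)^N. \]

Let $\mathcal T$ be the tangent bundle of $Y^\times$. For a map $\chi$ from an affinoid to $Y^\times$, a linear projection onto $\chi^*\mathcal T$ and the inverse function theorem identify nearby maps with small sections of $\chi^*\mathcal T$. Write $\exp_\chi(\sigma)$ for the map given by $\sigma$. Trivialise $\gamma^*\mathcal T$ on $|u|\leq\rho'$. On the bidisc $|v|\leq|\pi|$, $|w|\leq|w_0|$, extend this frame from $w=0$ to $n+1$ sections of $\Gamma^*\mathcal T$. We must solve
\[ \exp_\gamma(\sigma_1)=\exp_\Gamma(\sigma_2)(u-u_0,w)\qquad\text{on } U_1\cap U_2, \]
where $\sigma_i\in\OO(U_i)^{n+1}$ and $\sigma_1$ vanishes to order two at the marked points. Regard $w\in\OO(U_1\cap U_2)$ as a parameter. For $w=0$ the zero sections are a solution, and the linearised equation is $\sigma_1-\sigma_2=0$. The map $(\sigma_1,\sigma_2)\mapsto\sigma_1-\sigma_2$ has a bounded right inverse: divide by $\prod(u-u(p_i))^2$, split the Laurent series, and multiply back. By the implicit function theorem there is a solution for every small $w$, and it tends to zero with $w$. Since $w_N\to0$ on $U_1\cap U_2$, this gives a map $\phi$ on the open annulus $\Omega=\{|\pi|^2<|u-u_0|<\rho'\}$, arbitrarily close to the two given maps.

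For large $N$ the map $\phi$ is good, by Rouch\'e's theorem, and it has the same reduction as the given maps. The part of $T_\phi$ coming from $U_2$ is supported on $T_\Gamma$, so $L'\cdot\phi\leq L'\cdot\gamma$. The skeleton of $\Omega$ is a segment, and $\DD$ is attached to it at distance $2\val\pi$ from the inner end. The values of $h$ at the two ends do not depend on $\pi$. So as $\val\pi\to0$, $G(\omega)$ tends to zero and $\bar h(\omega)$ tends to the value at the inner end, which is less than $\beta'$. Now apply \eqref{l_shrink} with $\beta'$ in place of $\beta$.
\end{proof}

\section{Proof of \eqref{t_main}}\label{s_proof}

Passing to the Stein factorisation and shrinking the base, we may assume that $S$ is affine, $f_*\OO_X=\OO_S$ and $F=f^{-1}(s)$. We may also assume that the $P_i$ are distinct. Take a log resolution $\mu\colon Y\to X$ and a simple normal crossings divisor $E$ which contains the exceptional locus and the strict transform of $\Delta$. We arrange that $P_i=E_i$, and that $E$ supports an effective divisor whose negative is $\mu$-ample. Write $K_Y+B=\mu^*(K_X+\Delta)$ and let $J$ index the exceptional divisors. Then $a_i=a(P_i)$, and $B$ satisfies the hypotheses of \eqref{p_point}.

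\begin{lemma}\label{l_negative}
Let $B$ be any divisor satisfying the hypotheses of \eqref{p_point}, with $a_1\geq0$. Suppose that some $E_j$ with $a_j<0$ meets $Y_s$. Then there is a good disc $\phi$, with one marked point on $E_1$, such that $h(e)<0$ and $A\cdot\phi\leq a_1$.
\end{lemma}

\begin{proof}
Choose \'etale coordinates adapted to $E$ at a point of $E_1\cap Y_s$, the first of which defines $E_1$. Then $\gamma(u)=(t^2u,t,\dots,t)$ is an algebraic good map on $|u|<|t|^{-1}$. Its generic value has origin over $s$. Apply \eqref{p_point} over $k_1$, and then \eqref{p_glue} with $\beta=\epsilon=0$ and $L'=0$.
\end{proof}

\begin{proof}[Proof of (1) of \eqref{t_main}]
We may take $i=1$. If $a_1<0$ then a point will do. Otherwise take the disc given by \eqref{l_negative}. As $h(e)<0$, we have $\lambda_j(e)>0$ for some $j$ with $a_j<0$. So $T_\phi$ meets $E_1$ and $E_j$. Thus over some point of $S$ there is a rational tree of degree at most $a_1$ from the centre of $P_1$ to $\Nlc(X,\Delta)$. The set of such points is closed, and the argument applies to every affine neighbourhood of $s$. Hence this set contains $s$.
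\end{proof}

\begin{lemma}\label{l_absolute}
(2) of \eqref{t_main} holds if $S$ is a point and $(X,\Delta)$ is kawamata log terminal.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{JLR2} there is a morphism $\psi$ from a smooth projective curve $C'$ to the smooth locus of $X$ such that every quotient bundle of $\psi^*T_X$ has slope at least $2g(C')+1$. In particular $H^1(\psi^*T_X(-2q))=0$ for every $q\in C'$. The deformations of $\psi$ cover a dense subset of $X$, and a general one avoids any given subset of codimension two. So they lift to curves in $Y$ which miss the exceptional locus.

We smooth a comb, as in \cite[II.7]{Kollar96}. Let $C_0\subset Y$ be a general complete intersection curve and let $Z=C_0\cap E$. Attach $m$ of the curves above, $C_1,\dots,C_m$, at general points $q_i\in C_0$. Let $\mathcal V$ be the pullback of $T_Y$. On the comb, $h^1(\mathcal V)=h^1(\mathcal V|_{C_0})$ does not depend on $m$. Consider the scheme of morphisms to $Y$ over the $m$-dimensional base which smooths the nodes. It has dimension at least $\chi(\mathcal V)+m$ at the comb, and its central fibre has dimension at most $h^0(\mathcal V)$ there. So a subcomb with at least $m-h^1(\mathcal V)$ teeth can be smoothed, together with its map, in a one parameter family.

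In this family $Z$ extends to a set of transverse intersections with $E$, which includes all intersections with exceptional divisors. A suitable multiple of each tooth $C_i$ is Cartier, and restricts to $q_i$ on $C_0$ and to $-q_i$ on $C_i$. Twist $\mathcal V(-Z)$ by these multiples. For large $m$ the result has no $H^1$ on the central fibre, because
\[ H^1\bigl(C_0,\mathcal V(-Z+\textstyle\sum q_i)\bigr)=0\quad\text{and}\quad H^1(C_i,\mathcal V(-2q_i))=0. \]
So $H^1(C,\mathcal V(-Z))=0$ on a general fibre $C$. It follows that the positions of the points of $Z$ define, \'etale locally on $\Hom(C,Y)$, a smooth morphism to $C^Z$. Choose $p_i\in Z$ mapping to $E_i$, for $1\leq i\leq r$. Over a finite extension of $k(t)$ we can then move the $p_i$ into a single residue disc of $C$, and keep the other points of $Z$ outside it. This gives an algebraic good disc $\gamma$. Rescale $u$ so that $\gamma$ is defined on $|u|<\rho$, with $\rho>1$, the marked points lie in $\DD$, and $p_1=0$.

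Given $\epsilon>0$, choose $\beta>0$ small enough for $(*)$ to hold with $L'=0$. By \eqref{p_point} and \eqref{p_glue} there is a good disc with $A\cdot\phi\leq\sum_{i\leq r}a_i+\epsilon$. Since degrees are discrete, for small $\epsilon$ the image of $T_\phi$ is the required tree.
\end{proof}

We turn to the general case of (2). Shrinking $S$, we may assume that $(X,\Delta)$ is log canonical. If $\dim S>0$, let $\theta\geq0$ be the log canonical threshold of $\mathfrak m_s\OO_X$. Add to $\Delta$ the pullback of $\theta$ times the average of many general principal divisors through $s$. This keeps the pair log canonical, changes no degrees and increases no log discrepancy. So, in view of \eqref{l_absolute}, we may assume that $F$ contains a log canonical centre. Let $W\subset F$ be a minimal one.

Let $(X',\Delta')\to(X,\Delta)$ be a crepant $\QQ$-factorial divisorially log terminal model \cite[\S1.4]{Kollar13}. We construct it by running a minimal model program from a log resolution on which the inverse image of $W$ is a divisor. This program is an isomorphism at the generic point of each log canonical centre of $(X',\Delta')$. So every such centre with image $W$ lies in a component of $\lfloor\Delta'\rfloor$ with image $W$.

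Let $V_i(d)\subset F$ be the union of the rational trees in $F$ of degree at most $d$ which meet the centre of $P_i$. These sets are closed, and only finitely many occur for $d\leq a_i$. We choose $Y$ so that it dominates $X'$, and so that $\mathcal I_W\OO_Y=\OO_Y(-D_W)$ with $D_W$ supported on $E$. We also require that, whenever $d\leq a_i$ and $W\not\subset V_i(d)$, the inverse image of $V_i(d)$ is a union of components of $E$.

\begin{lemma}\label{l_descend}
For each $i$ there is $d_i\leq a_i$ such that one of the following holds.
\begin{enumerate}
\item $W\subset V_i(d_i)$.
\item There are distinct components $E_*$ and $E_j$ of $E$ which meet, such that $a_*=0$, $\mu(E_*)=W$, $\mu(E_j)\subset V_i(d_i)$ and $a_j\leq a_i-d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $i=1$ and use one marked point, on $E_1$. We may assume that $\mu(E_1)\neq W$, since otherwise (1) holds with $d_1=0$.

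For small $\eta>0$ the divisor $B+\eta D_W$ satisfies the hypotheses of \eqref{l_negative}. As $W$ is minimal, its coefficient along a component $E_l$ exceeds one exactly when $a_l=0$ and $\mu(E_l)=W$. So there is a good disc $\gamma$ with $\lambda_l(e)>0$ for such an $l$. By (1) of \eqref{l_finite} we may take $\gamma$ algebraic. Rescale $u$ so that $\gamma$ is defined on $|u|<\rho$, with $\rho>1$ close to one. Then the origin of its generic value $z$ lies on $E_l$. The image of $E_l$ in $X'$ lies in a component $E'_*$ of $\lfloor\Delta'\rfloor$ with image $W$. Let $E_*$ be its strict transform.

We next remove every $\lambda_j(e)$ except $\lambda_*(e)$. From now on $J$ indexes only the divisors exceptional over $X'$, so $\gamma$ remains good. The pair $(X',E'_*)$ is purely log terminal. Let $B'$ be its crepant pullback to $Y$, plus a small effective divisor with support $E-E_*$ whose negative is ample over $X'$. Such a divisor exists because $X'$ is $\QQ$-factorial. Then $a'_*=0$, $a'_j>0$ for $j\neq*$, and $a'_j<1$ for $j\notin J$. Put $B'_\eta=B'+\eta E_*$. Choose $\eta_0>0$, and the pullback $L'$ of an ample divisor on $X'$, so that $L'-(K_Y+B'_\eta)$ is ample for $0\leq\eta\leq\eta_0$.

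For $0<\eta\leq\eta_0$ apply \eqref{p_point} to $B'_\eta$ and $z$, taking for both $X$ and $S$ an affine open subset of $X'$ which contains the image of the origin of $z$. That point lies on $E'_*$, so we may take $\beta=0$. The resulting disc $\Gamma$ has $L'\cdot\Gamma=0$. By \eqref{p_glue} there is a good disc $\phi_\eta$ with
\[ \sum_{j\neq*}a'_j\lambda_j(e)<\eta\lambda_*(e),\qquad d_{B'_\eta}(\phi_\eta)+L'\cdot\phi_\eta\leq a'_1+L'\cdot\gamma. \]
The second inequality bounds $c(\phi_\eta)$ independently of $\eta$. So one of the finitely many discs in (1) of \eqref{l_finite} satisfies the first inequality for arbitrarily small $\eta$. It has $\lambda_*(e)>0$ and $\lambda_j(e)=0$ for $j\neq*$.

Among the good discs with this property, let $\phi$ have least complexity. The arc $\phi_e$ lies in $E_*$ and in no other component of $E$. Apply \eqref{p_bb} to the original divisor $B$. Since $a_j\leq1$ for $j\notin J$, and $a_*=0$, we get
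\[ d_1:=A\cdot\phi\leq a_1+\partial h=a_1-\sum_{j\neq*}a_j\ord_e\phi_e^*s_j. \]
Let $y\in E_*$ be the origin of $\phi_e$. The tree $T_\phi$ joins $E_1$ to $y$, so it lies over $s$, and $\mu(y)\in V_1(d_1)$. If (1) fails, then by the choice of $Y$ the point $y$ lies on some $E_j$ with $\mu(E_j)\subset V_1(d_1)$, and $j\neq*$. All log discrepancies are non-negative, so $d_1\leq a_1-a_j$.
\end{proof}

\begin{proof}[Proof of (2) of \eqref{t_main}]
Let $W^\nu$ be the normalisation of $W$. We use \cite[Theorem 1.2 and Definition 1.3]{FH}. Since $W$ is minimal, the pullback of $K_X+\Delta$ to $W^\nu$ is the log canonical divisor of a generalised kawamata log terminal pair, with rational nef part $\mathbf M$. The log discrepancy of a divisor $Q$ over $W^\nu$ is the infimum of the log canonical thresholds, over the generic point of $Q$, of the pullback of $Q$ with respect to $(E_*,(B-E_*)|_{E_*})$. Here $E_*$ runs over all divisors of log discrepancy zero with centre $W$, on suitable log resolutions.

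Suppose that (1) of \eqref{l_descend} fails for $i$. Then a component of $E_*\cap E_j$ does not dominate $W$. Its valuation restricts to a positive integral multiple of the valuation of a divisor $Q_i$ over $W^\nu$. The centre of $Q_i$ maps into $V_i(d_i)$, and its log discrepancy is at most $a_j\leq a_i-d_i$.

For small $\epsilon>0$ the divisor $\mathbf M+\epsilon A$ is nef and big on a resolution of $W^\nu$. Replace it by a suitable $\QQ$-linearly equivalent effective divisor and push forward. We obtain a kawamata log terminal pair $(W^\nu,\Delta_W)$ with $-(K_{W^\nu}+\Delta_W)\sim_\QQ(1-\epsilon)A$, whose log discrepancies are no larger than those above. By \eqref{l_absolute} there is a rational tree $T_0$ in $W$ which meets every $V_i(d_i)$, with
\[ (1-\epsilon)A\cdot T_0\leq\sum_{i\leq r}(a_i-d_i). \]
If there are no divisors $Q_i$, we take $T_0$ to be a point. Since degrees are discrete, for small $\epsilon$ we may drop the factor $1-\epsilon$. For each $i$, attach to $T_0$ a tree of degree at most $d_i$ which meets the centre of $P_i$. The result has degree at most $\sum_{i\leq r}a_i$.
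\end{proof}

\section{Proof of the corollaries}\label{s_corollaries}

As before we assume that $f_*\OO_X=\OO_S$ and $F=f^{-1}(s)$. We may also assume that $\dim F>0$.

\begin{lemma}\label{l_points}
Let $x_1,\dots,x_r\in F$. After a smooth base change which does not change $F$, there are divisors $P_i$ over $X$ with $a(P_i)=\dim_{x_i}F$, such that the centre of $P_i$ meets $F$ exactly in $x_i$.
\end{lemma}

\begin{proof}
Let $n_i=\dim_{x_i}F$. Choose a morphism $\varphi_i$ from a neighbourhood of $x_i$ in $X$ to $\Af^{n_i}$, such that $x_i$ is an isolated zero of $\varphi_i$ on $F$. Make the base change to $S'=S\times\prod\Af^{n_i}$. Let $Z_i\subset X\times\prod\Af^{n_i}$ be the locus where the $i$-th affine coordinate equals $\varphi_i$. Then $Z_i\to S'$ is quasi-finite at $(x_i,0)$. After passing to an \'etale neighbourhood of $(s,0)$, the component of $Z_i$ through $x_i$ is finite over the base and meets $F$ only in $x_i$. It has codimension $n_i$, and its generic point lies in the smooth locus and outside the boundary. Blowing it up gives $P_i$.
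\end{proof}

\begin{proof}[Proof of \eqref{c_points}]
Apply \eqref{t_main} to the divisors given by \eqref{l_points}.
\end{proof}

\begin{proof}[Proof of \eqref{c_hm}]
First suppose that $g$ is the identity. Take $S$ affine, and replace the given points by divisors, using \eqref{l_points}. Write $-K_X\sim_{\QQ,f}H+D$, with $H$ ample and $D$ effective. Put $\Theta=(1-\epsilon)\Delta+\epsilon D$. Then $-(K_X+\Theta)\sim_{\QQ,f}(1-\epsilon)A+\epsilon H$ is ample, and $\Nklt(X,\Theta)\subset\Nklt(X,\Delta)$ for small $\epsilon$.

We apply \eqref{t_main} to $(X,\Theta)$. In case (2) we use its second part. In case (1) we use its first part if $F$ meets $\Nlc(X,\Theta)$. If it does not, we use the second part, taking for $P_2$ a divisor whose centre meets $F$ and whose log discrepancy for $(X,\Delta)$ is at most zero. In each case we get a tree for which $(1-\epsilon)A\cdot T$ is at most the stated bound plus $O(\epsilon)$. Since degrees are discrete, the stated bound holds for small $\epsilon$.

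In general we may assume that $g$ is a projective resolution. Take a chain in the tree just constructed, and in case (1) stop it as soon as it reaches $\Nklt(X,\Delta)$. Then every curve of the chain meets the kawamata log terminal locus, and the nodes lie in that locus. Over that locus, $g$ has a section over every curve and its fibres are rationally chain connected, by \cite[Corollaries 1.10 and 1.6]{HM}. So we can lift each curve birationally, and join the lifts to each other and to the given points by chains in fibres of $g$. The added chains have $g^*A$-degree zero. Sharpness was shown in \S\ref{s_examples}.
\end{proof}

\end{document}
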